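# THE OUTER AUTOMORPHISM GROUP OF AN APPROXIMATELY FINITE DIMENSIONAL FACTOR IS A COMPLETE INVARIANT

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two approximately finite dimensional factors, not of type I, are isomorphic as soon as their outer automorphism groups are isomorphic as abstract groups. No continuity or measurability is assumed. Outside type III₁, every such isomorphism is implemented on $\overline{\rm Int}(M)/{\rm Int}(M)$ by a linear or conjugate linear stable isomorphism of the factors. For the hyperfinite II₁ factor $R$ this gives ${\rm Out}({\rm Out}(R))\cong\mathbb R_+^*\times\mathbb Z/2$. We also characterize by this group the tensor products of $R$ with full finite factors.

## §0. Introduction

The countable amenable subgroups of ${\rm Out}(M)$, for an approximately finite dimensional (AFD) factor $M$, are known up to conjugacy. The classification began with Connes [Cnn2, Cnn4], Jones [J] and Ocneanu [Ocn]. It was finished by Katayama and Takesaki [KtT], whose main invariant is pulled back from a cohomology class of ${\rm Out}(M)$ itself, the intrinsic modular obstruction. For the recent progress on flows, see [HM]. In all this work the factor is given, and its flow of weights supplies the coefficients. Here we are given only the multiplication table of ${\rm Out}(M)$, and we recover the factor.

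There are reasons to doubt that this can be done. The flows of weights of the Powers factors differ only by a rescaling of time, so the classification of outer actions has the same shape for all of them. Among general II₁ factors, continuum many share one outer automorphism group [PV]. Dye's theorem [Dy] recovers a factor from its unitaries, but these are exactly what has been divided out, and the quotient topology is not Hausdorff.

Put
$$
M^\infty=M\,\bar\otimes\, B(\ell^2),\qquad {\rm Out}_0(M)=\overline{\rm Int}(M)/{\rm Int}(M)={\rm Out}_0(M^\infty).
$$

**Theorem.** *Let $M$ and $N$ be AFD factors with separable preduals, not of type* I.

i) *If ${\rm Out}(M)$ and ${\rm Out}(N)$ are isomorphic as abstract groups, then $M\cong N$.*

ii) *If neither factor is of type* III₁*, then every abstract isomorphism $\Phi:{\rm Out}_0(M)\to{\rm Out}_0(N)$ has the form*
$$
\Phi[\alpha]=[\pi\circ\alpha\circ\pi^{-1}]
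$$
*for a linear or conjugate linear $*$-isomorphism $\pi:M^\infty\to N^\infty$.*

iii) *The automorphism group of ${\rm Out}(R)$ is the group of linear and conjugate linear automorphisms of $R^\infty$ modulo inner ones. Hence*
$$
{\rm Out}({\rm Out}(R))\cong\mathbb R_+^*\times\mathbb Z/2 .
$$

iv) *An arbitrary* II₁ *factor $N_1$ with separable predual satisfies ${\rm Out}_0(N_1)\cong{\rm Out}(R)$ if and only if $N_1\cong R\,\bar\otimes\,N_0$ with $N_0$ a full finite factor.*

Thus the discrete group ${\rm Out}(M)$ determines the parameter of a Powers factor, and the flow of weights of a Krieger factor together with its time scale. The assertion (i) includes type III₁. We do not prove (ii) for that type.

The closest earlier result known to us is that the symmetric group modulo the finitary permutations has infinite cyclic outer automorphism group [ACM]. For other quotients of this kind the answer can depend on set theory, as it does for the Calkin algebra [PW, Fr]; see also [DT] for tracial reduced products. Our proof uses no additional axiom.

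The proof has three stages. In §3 we show that $\Phi$ is automatically definable, by characterizing enough automorphisms through countably many equations. In §4 a Baire category argument, in the spirit of the lifting methods of [Fr], produces an isomorphism of asymptotic centralizers. In §5 we show that it is spatial. Along the way we borrow Connes' countability argument [Cnn5], the averaging of almost representations due to Kazhdan and Gowers–Hatami in the form of [DOT], and Popa's intertwining technique [Pp]. For $R$, a stability theorem related to Lemma 5.3 was proved in [AT].

## §1. Preliminary and Notations

All factors have separable preduals. We write $\mathcal A_M=\overline{\rm Int}(M)$, a Polish group, and $[\alpha]$ for the class of $\alpha$ in ${\rm Out}(M)$. The Polish group $PU(M)=U(M)/\mathbb T$ is identified, as a Borel group, with ${\rm Int}(M)$. For a faithful normal state $\varphi$, let $\xi_\varphi\in L^2(M)_+$ be its vector, $\|x\|_\varphi=\|x\xi_\varphi\|$ and $\|x\|^\#_\varphi=\|x\|_\varphi+\|x^*\|_\varphi$.

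Fix a free ultrafilter $\omega$. The asymptotic centralizer $M_\omega$ consists of the classes of bounded $\omega$-centralizing sequences. It has a canonical trace $\tau$, and ${\rm Cnt}(M)$ is the kernel of the action of ${\rm Aut}(M)$ on it. For a non-zero projection $p\in M^\infty$, we identify $M_\omega$ with $(pM^\infty p)_\omega$ by $(x_k)\mapsto(p(x_k\otimes1)p)$.

We use the following known results.

**(A)** [Cnn3, Kr, Hg]. There is one AFD factor of each type II₁, II$_\infty$ and III$_\lambda$, $0<\lambda\le1$. Those of type III₀ are classified by the flow of weights $\{\mathcal C,\mathbb R,\theta\}$. Each of these factors $M$ is isomorphic to $M\bar\otimes R$ and to its complex conjugate.

**(B)** [Cnn2, KwST, ST]. For an infinite AFD factor not of type I, the modulus gives ${\rm Out}(M)/{\rm Out}_0(M)\cong{\rm Aut}_\theta(\mathcal C)$. The group ${\rm Cnt}(M)/{\rm Int}(M)$ is the abelian group $H^1_\theta=H^1_\theta(\mathbb R,U(\mathcal C))$ and lies in ${\rm Out}_0(M)$. It is trivial in type II$_\infty$ and is $\mathbb R$ in type III₁. Also ${\rm Out}_0(R)={\rm Out}(R)$ and ${\rm Cnt}(R)={\rm Int}(R)$.

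**(C)** [Cnn2]. The group ${\rm Out}(R)$ is simple. A factor is McDuff, i.e., $M\cong M\bar\otimes R$, if and only if $M_\omega$ is non-commutative, and then $M_\omega$ is of type II₁. For a McDuff factor:

- ${\rm Cnt}(M)/{\rm Int}(M)$ is the centralizer of ${\rm Out}_0(M)$ in ${\rm Out}(M)$;
- an automorphism $\alpha$ of asymptotic period $p$ is outer conjugate to $\alpha\otimes{\rm id}_R$ and to $\alpha\otimes s_p$, where $s_p\in{\rm Aut}(R)$ is the model of outer period $p$;
- all approximately inner automorphisms of asymptotic period $0$ are outer conjugate.

**(D)** [Dy]. A bijection between the projection lattices of two von Neumann algebras without type I₂ summand, preserving orthogonality in both directions, extends to the direct sum of a $*$-isomorphism and a $*$-anti-isomorphism.

If a group of unitary operators moves a vector $\xi$ by at most $c$, the vector of least norm in the closed convex hull of the orbit is invariant and within $c$ of $\xi$. We call this *averaging*.

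**Lemma 1.1.** *If $M$ is AFD and not of type* I*, then ${\rm Out}_0(M)$ is perfect and is the smallest non-abelian normal subgroup of ${\rm Out}(M)$.*

*Proof.* Identify $M$ with $M\bar\otimes R$ and put $H={\rm id}\otimes{\rm Out}(R)\subset{\rm Out}_0(M)$. By (B), a non-abelian normal subgroup $K$ contains a class $[\alpha]$ of asymptotic period $p\ne1$. Hence it contains $[\alpha\otimes s_p]$. Taking commutators with $H$ gives $K\cap H\neq1$, so $K\supset H$ by simplicity.

Therefore $K$ contains every approximately inner class of asymptotic period $0$. Any $\beta\in\mathcal A_M$ is outer conjugate to $(\beta\otimes s_0)({\rm id}\otimes s_0)^{-1}$, so $K\supset{\rm Out}_0(M)$. This applies in particular to the commutator subgroup of ${\rm Out}_0(M)$, which contains $H$. ∎

**Lemma 1.2.** *In a tracial von Neumann algebra of type* II₁*, every unitary is a $\|\cdot\|_2$-limit of products of four symmetries.*

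*Proof.* By spectral approximation it suffices to treat a scalar $z$ in a corner. For large even $n$ it is close to
$$
{\rm diag}(z,\dots,z,z^{1-n})={\rm diag}(z,z^{-1},z^3,z^{-3},\dots)\,{\rm diag}(1,z^2,z^{-2},z^4,z^{-4},\dots,1).
$$
Each factor on the right is a product of two symmetries. ∎

## §2. Model Construction

We fix concrete *models* for the AFD factors of type II₁ and III$_\lambda$, $0\le\lambda<1$. Let $I$ be a countably infinite set of *sites*, with a fixed enumeration. For a faithful state $\rho$ on $M_2(\mathbb C)$ and $S\subset I$, put
$$
L_S=\bigotimes_{i\in S}(M_2(\mathbb C),\rho),\qquad L=L_I .
$$
For infinite $S$, the centralizer of the product state on $L_S$ is a hyperfinite II₁ factor. Each model has the form $M=M_0\bar\otimes L$, with a product state $\varphi$.

**Types II₁ and III$_\lambda$, $0<\lambda<1$.** Take $M_0=\mathbb C$ and the appropriate $\rho$. Let $P=M_\varphi$. Let $F_n$ be the algebra of the first $n$ sites, with matrix units $e_{ab}$ diagonalizing $\varphi$.

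**Type III₀.** Represent the flow of weights under a ceiling function bounded below by $r_0>0$. We may identify the orbit relation of the base with the tail relation on $X=\{0,1\}^{\mathbb N}$, with an ergodic quasi-invariant probability measure $\mu$ [Tk, Chapter XIII]. The flow is then the one associated with a real cocycle $c$ such that $|c(x,x')|\ge r_0$ for $x\neq x'$.

Let $\delta_\mu$ be the logarithmic Radon–Nikodym cocycle, and write $\partial f(x,x')=f(x)-f(x')$. Let $x^{(k)}$ be $x$ with its first $k$ coordinates replaced by $0$. Then
$$
\delta_\mu-c=\sum_{k\ge0}\partial f_k,\qquad f_k(x)=(\delta_\mu-c)(x^{(k)},x^{(k+1)}).
$$
Choose constants $t_k$ and integer valued functions $n_k\ge2$, depending on finitely many of $x_{k+1},x_{k+2},\dots$, such that $|f_k+t_k-\log n_k|\le2^{-k}$ off a set of measure at most $2^{-k}$. The series $h=\sum_k(f_k+t_k-\log n_k)$ converges almost everywhere.

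Let $Y=\{(x,y):1\le y_k\le n_k(x),\ k\ge0\}$. Give it the measure $\nu$ which is $\mu$ on the base and uniform on the fibres. Let $M_0$ be the Krieger factor of the relation of differing in finitely many coordinates, with the state given by $\nu$. We have
$$
\delta_\nu=\delta_\mu-\sum_k\partial\log n_k=c+\partial h .
$$
So $e^{-h}\nu$ defines a lacunary weight, with centralizer
$$
P^0=\int_X^\oplus\bigotimes_{k\ge0}M_{n_k(x)}(\mathbb C)\,d\mu(x).
$$
The relation is ergodic on each fibre, so $M_0$ has the prescribed flow of weights. Put $L=R$, $M=M_0\bar\otimes L$ and $P=P^0\bar\otimes L$. Then $Z(P)=L^\infty(X)$ and $Z(P)'\cap M=P$.

Choose an increasing sequence $m(n)\ge n$ such that $n_0,\dots,n_{n-1}$ depend only on $x_1,\dots,x_{m(n)}$. Consider the cylinders $(x_1,\dots,x_{m(n)};y_0,\dots,y_{n-1})$. If two of them, $a$ and $b$, agree in $x_{n+1},\dots,x_{m(n)}$, let $e_{ab}$ be the partial isometry replacing $b$ by $a$. Let $F_n$ be generated by these and by the first $n$ sites. We again write $e_{ab}$ for the product matrix units of $F_n$.

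**Common features.** In every model, $P\subset M_\varphi$ is the centralizer of a lacunary weight. The $F_n$ are finite dimensional and increase to $M$. Moreover $e_{ab}Pe_{ba}\subset P$. Put
$$
P_0=P,\qquad P_n=P\cap F_n'\cong Z(P_n)\bar\otimes R .
$$
In type III₀, $P_n$ consists of the fields involving only the $x_k$ with $k>n$, the $y_k$ with $k\ge n$, and the sites beyond $n$.

An element of $P$ is *local* if it involves only finitely many sites and variables. If it involves $y_k$, we count the variables of $n_k$ as involved too. Local unitaries are dense in $U(P_n)$.

If $u_j\in U(P_{l_j})$ commute and $l_j\to\infty$, then $\prod_j{\rm Ad}(u_j)$ converges in $\mathcal A_M$. Indeed, the partial products and their inverses preserve $\varphi$ and are eventually constant on each $F_n$. A $\|\cdot\|_2$-summable change of the $u_j$, within mutually commuting subalgebras of $P$, changes the product by an inner automorphism.

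A *reduction* of the model is a pair $(\tilde M,\tilde P)=(pM^\infty p,\,pP^\infty p)$, with $p$ a non-zero projection of $P^\infty$.

**Lemma 2.1.** i) *For $e=e_{bb}\in F_n$ we have $ePe=P_ne$.*

ii) *A bounded sequence is centralizing if and only if, for each $n$, its $\|\cdot\|^\#_\varphi$-distance from $P_n$ tends to $0$. The same holds along $\omega$.*

iii) *If $M$ is of type* III *and $p$ is properly infinite in $P^\infty$, then $\tilde M=\tilde P\rtimes_\vartheta\mathbb Z$ for a free action $\vartheta$. In particular $\tilde P'\cap\tilde M=Z(\tilde P)$.*

*Proof.* Fix one index $b$ in each simple summand of $F_n$, and put $E_n(x)=\sum_{a,b}e_{ab}xe_{ba}$. This map sends $P$ into $P_n$, and $E_n(x)e_{bb}=e_{bb}xe_{bb}$. This gives (i).

By lacunarity, convolving the modular group with a suitable $L^1$-function of integral one maps $M$ into $P$. Neither this operation nor $E_n$ changes the class of a centralizing sequence. Conversely, $P_n$ commutes with the functionals $a\varphi$, $a\in F_n$, and these are dense in $M_*$ as $n$ varies. The version along $\omega$ follows by passing to subsequences.

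The assertion (iii) is the discrete decomposition for a lacunary weight of infinite multiplicity [Cnn1, §§4.4, 5.3]. ∎

**Lemma 2.2.** *Modulo ${\rm Int}(M)$, every $\alpha\in\mathcal A_M$ is a product of two automorphisms of the form*
$$
\prod_j{\rm Ad}(u_j),\tag{2.1}
$$
*where $l_1<l_2<\cdots$ and $u_j\in U(P_{l_j})$ involves only sites and variables of index less than $l_{j+1}$.*

*Proof.* By Lemma 2.1(ii), for each $n$ and $\varepsilon$ there is an arbitrarily small open neighborhood $O(n,\varepsilon)$ of ${\rm id}$ in $\mathcal A_M$ inside the closure of
$$
\{{\rm Ad}(zv):\ v\in U(P_n)\text{ local},\ z\in U(M),\ \|z-1\|_\varphi^\#<\varepsilon\}.
$$
After an inner perturbation, assume $\gamma_1=\alpha\in O(1,1)$.

Suppose that $\gamma_j\in O(l_j,\varepsilon_j)$ and $z_i,v_i$, $i<j$, have been found. Choose $\varepsilon_{j+1}$, and choose $l_{j+1}>l_j$ beyond all indices involved in $v_1,\dots,v_{j-1}$. Then take $a_j={\rm Ad}(z_jv_j)$, from the above set for $(l_j,\varepsilon_j)$, so close to $\gamma_j$ that
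$$
\gamma_{j+1}=\begin{cases}a_j^{-1}\gamma_j,&j\text{ odd},\\ \gamma_ja_j^{-1},&j\text{ even},\end{cases}
$$
lies in $O(l_{j+1},\varepsilon_{j+1})$. We let these neighborhoods shrink to ${\rm id}$. Now
$$
\alpha=a_1a_3\cdots a_{2k-1}\,\gamma_{2k+1}\,a_{2k}\cdots a_4a_2 .
$$

Write $z_1v_1z_3v_3\cdots z_{2k-1}v_{2k-1}=Z_k\,v_1v_3\cdots v_{2k-1}$. Since the $v_i$ centralize $\varphi$, we have $\|Z_k^*Z_{k+1}-1\|^\#_\varphi<\varepsilon_{2k+1}$. This number is chosen after $Z_k$, so we can make $Z_k$ converge in $U(M)$. The even product is handled in the same way, with the $z_i$ collected on the right. The odd $v_j$ and the even $v_j$ give the two automorphisms. ∎

A $\tilde P$-$\tilde M$ correspondence is *centrally trivial* if $\lim_\omega\|x_k\eta-\eta x_k\|=0$ for every vector $\eta$ and every bounded sequence in $\tilde P$ which is $\omega$-centralizing in $\tilde M$.

**Lemma 2.3.** *A centrally trivial $\tilde P$-$\tilde M$ correspondence embeds in a multiple of $L^2(\tilde M)$.*

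*Proof.* The Morita equivalence given by $p$ preserves central triviality, so we may assume $(\tilde M,\tilde P)=(M,P)$. By averaging, the vectors commuting with some $P_n$ are dense.

Let $\eta$ be such a vector. The center of $F_n$ lies in $P_n$, so $\eta=\sum(e_{aa}\eta e_{ba})e_{ab}$, summed over $a,b$ in a common summand. Put $e=e_{aa}$ and $\eta'=e\eta e_{ba}$. Then $\eta'=e\eta'e$ commutes with $P_ne=ePe$.

Take $\zeta\in L^2(M)_+$ with $\langle\zeta y,\zeta\rangle=\langle\eta'y,\eta'\rangle$ for $y\in M$. By uniqueness, $\zeta=e\zeta e$ also commutes with $ePe$. Hence
$$
\langle x\eta'y,\eta'\rangle=\langle\eta'\,exe\,y,\eta'\rangle=\langle x\zeta y,\zeta\rangle,\qquad x\in P,\ y\in M .
$$
So the correspondence is spanned by subcorrespondences which embed in $L^2(M)$. ∎

## §3. Analyticity of the Graph of an Isomorphism

Throughout §§3–5, $M$ is a model, $N$ is a factor, and $\Phi:{\rm Out}_0(M)\to{\rm Out}_0(N)$ is an isomorphism of abstract groups. Put
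$$
\mathcal G=\{(\alpha,\alpha')\in\mathcal A_M\times\mathcal A_N:\ \Phi[\alpha]=[\alpha']\}.
$$

**Theorem 3.1.** *The set $\mathcal G$ is analytic.*

Call a subset of $\mathcal A_M$ *tame* if it lies in the projection of an analytic subset of $\mathcal G$. Points are tame, and so is ${\rm Int}(M)$. Since $\mathcal G$ is a group, countably many tame sets generate a tame subgroup. It suffices to prove that $\mathcal A_M$ is tame, because an analytic set $E$ witnessing this satisfies $\mathcal G=E\cdot(\{{\rm id}\}\times{\rm Int}(N))$. Four lemmas lead to this.

**Lemma 3.2.** *Let $\mathcal U\subset U(M_\varphi)$ be a group, and let $\beta\in{\rm Aut}(M)$ satisfy $\|\beta(u)-u\|_\varphi\le\frac12$ on $\mathcal U$. Then $[\beta]$ commutes with $[\gamma]$ for every $\gamma$ in the closure of ${\rm Ad}\,\mathcal U$.*

*Proof.* Average $\xi_\varphi$ under $\xi\mapsto\beta(u)\xi u^*$ and take the polar decomposition. We obtain a partial isometry $v\ne0$ with $\beta(u)v=vu$ on $\mathcal U$. Put $p=v^*v$ and $\gamma'=\beta\gamma\beta^{-1}$. In the limit,
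$$
\gamma(p)=p,\qquad\gamma'(vxv^*)=v\gamma(x)v^*,\quad x\in M .
$$
So $w=v^*\gamma'(v)$ satisfies $w\gamma'(x)w^*=\gamma(x)$ on $pMp$. Choose partial isometries $a_i$ with $a_i^*a_i\le p$ and $\sum a_ia_i^*=1$. The unitary $\sum\gamma(a_i)w\gamma'(a_i)^*$ carries $\gamma'$ to $\gamma$. ∎

Fix a free subgroup $\Gamma$ of rank two and finite index in $SL_2(\mathbb Z)$. The letter $s$ runs over its two generators.

**Lemma 3.3.** *Suppose $(M,\varphi)=(R_1,\tau)\bar\otimes(M_1,\varphi_1)$ with $R_1\cong R$. There is a countable set $\Lambda_1\subset{\rm Aut}(R_1)\otimes{\rm id}$ such that every $\beta\in{\rm Aut}(M)$ commuting with $\Lambda_1$ modulo ${\rm Int}(M)$ fixes $(R_1)_\omega\subset M_\omega$ pointwise.*

*Proof.* Let $K_0$ be the group of automorphisms fixing $(R_1)_\omega$ pointwise. We first show that $\beta\in K_0$ if and only if $\beta$ commutes with all of ${\rm Aut}(R_1)$ modulo ${\rm Int}(M)$.

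Let $\beta\in K_0$, and write $R_1$ as an infinite tensor product of matrix algebras. Lemma 3.2 applies to the unitary group of a sufficiently remote tail. Modulo inner automorphisms, every automorphism of $R_1$ is an approximately inner automorphism of this tail. This gives one implication.

For the other, the set $\{(w,\gamma):\beta\gamma\beta^{-1}=w\gamma\}$ is a closed subgroup of $PU(M)\rtimes{\rm Aut}(R_1)$ projecting bijectively onto ${\rm Aut}(R_1)$. By the open mapping theorem, $w$ depends continuously on $\gamma$. For $\gamma={\rm Ad}(u)$ we have $w=\beta(u)u^*$. Hence $\beta(u)\in\mathbb Tu$ for every unitary $u\in(R_1)_\omega$. So $\beta$ fixes the unitaries of non-zero trace, and $\beta\in K_0$.

Now present $R_1$ by unitaries $W_a$, $a\in\mathbb Z^2$, with $W_aW_b=e^{i\det(a,b)}W_{a+b}$, and put $\gamma_s(W_a)=W_{sa}$. Let $K\supset K_0$ be the group of $\beta$ for which there are unitaries $w_s$ with $\beta\gamma_s\beta^{-1}={\rm Ad}(w_s)\gamma_s$. Two such systems $(\beta,w)$ and $(\beta',w')$ define a representation of $\mathbb Z^2\rtimes\Gamma$ on $L^2(M)$:
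$$
a\cdot\xi=\beta(W_a)\,\xi\,\beta'(W_a)^*,\qquad s\cdot\xi=w_s(U_{\gamma_s}\xi)w_s'^* .
$$
Here $U_\gamma$ is the standard implementation. The vector $U_\beta\xi_\varphi$ is invariant if the systems coincide, and almost invariant if $(\beta',w')$ is near $(\beta,w)$.

The pair $(\mathbb Z^2\rtimes\Gamma,\mathbb Z^2)$ has property (T) [BHV]. So for nearby systems there is $\eta\neq0$ with $\beta(x)\eta=\eta\beta'(x)$ for $x\in R_1$. If $(x_k)$ is central in $R_1$, the centralizing sequence $y_k=\beta(x_k)-\beta'(x_k)$ then satisfies
$$
\|\eta\|^2\,\tau(y^*y)=\lim_\omega\|y_k\eta\|^2=0 .
$$
Thus the coset $\beta K_0$ is locally constant on the separable metrizable space of systems, and $K/K_0$ is countable.

For each non-trivial coset $\beta K_0$ choose $\gamma\in{\rm Aut}(R_1)$ with $[\gamma]$ not commuting with $[\beta]$. It then commutes with no class from that coset. These $\gamma$ and the two $\gamma_s$ form $\Lambda_1$. ∎

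The group ${\rm Sym}(I)$ acts by permuting the sites, and this gives a continuous homomorphism into $\mathcal A_M$. Identify
$$
I=\mathbb N\times(\Gamma\times\{0,1\}),
$$
and call the two coordinates the *row* and the *column*. Let $\Delta(\sigma)$ be the permutation of rows given by $\sigma\in{\rm Sym}(\mathbb N)$. Let $c_0,c_1$ be the two columns over the identity of $\Gamma$.

Let $t_{k,c}\in P$ be the symmetry flipping the sites $(2k-1,c)$ and $(2k,c)$. For finite sets $A\subset\mathbb N$ and $C$ of columns, put
$$
t(A,C)=\prod_{k\in A,\,c\in C}t_{k,c},\qquad\iota=\prod_k{\rm Ad}(t_{k,c_0}t_{k,c_1}).
$$

**Lemma 3.4.** *There is a countable set $\Lambda\subset\mathcal A_M$ such that:*

a) *each element of $\Lambda$ commutes with the image under $\Delta$ of an open subgroup of ${\rm Sym}(\mathbb N)$;*

b) *if $[\beta]$ commutes with the classes of $\Lambda$, then it commutes with $[\iota]$.*

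*Proof.* Let $\alpha_s$ be left translation of the columns by $s$, and let $\kappa$ exchange the columns $c_0$ and $c_1$. Let $C_J$ be the ball of radius $J$ in $\Gamma\times\{0\}$. Then
$$
\alpha_s(t(A,C_J))=b(A,s,J)\,t(A,C_J),\qquad b(A,s,J)=t(A,\,sC_J\triangle C_J).\tag{3.1}
$$

Fix a non-empty $A$ and $s$, and let $J$ run over the positive even integers. The elements $b(A,s,J)$ have disjoint supports inside a fixed finite set of rows. Enlarge these supports to disjoint infinite sets $I_J$ in the same rows. In the centralizer of $L_{I_J}$ choose a matrix subfactor $D_J\ne\mathbb C$ with a unitary within $1/J$ of $b(A,s,J)$.

The $D_J$ generate a tensor factor $R_1$ as in Lemma 3.3. The resulting set $\Lambda_{A,s}$ acts on finitely many rows only. Let $\Lambda$ consist of $\kappa$, the $\alpha_s$ and all the $\Lambda_{A,s}$. Then (a) holds.

Let $\beta$ be as in (b). By Lemma 3.3, for each $A$ and $s$,
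$$
\|\beta(b(A,s,J))-b(A,s,J)\|_\varphi\to0\qquad(J\to\infty,\ J\text{ even}).
$$
Take any finite sets $A_k\subset[k,\infty)$. Choose $J_k$ so large that $\beta$ fixes the elements $b_s=(b(A_k,s,J_k))_k$ of $M_\omega$. Put
$$
u=(t(A_k,C_{J_k}))_k\in M_\omega,\qquad z=u^*\beta(u).
$$
On $M_\omega$, the automorphism $\beta$ commutes with $\alpha_s$ and $\kappa$. So (3.1) gives $\alpha_s(z)=(b_su)^*\beta(b_su)=z$.

The representation of $\Gamma$ on $L^2(M)\ominus L^2(M_0)$ is a multiple of the regular one, and so has a spectral gap. Hence $z$ lies asymptotically in $M_0$, and $\kappa(z)=z$. It follows that $\beta$ fixes
$$
\kappa(u)u^*=(t(A_k,\{c_0,c_1\}))_k .
$$
The sets $A_k$ were arbitrary. So for large $n$, Lemma 3.2 applies to the group $\{t(A,\{c_0,c_1\}):A\subset[n,\infty)\text{ finite}\}$. This gives (b). ∎

A *block automorphism* is a product $\prod_j{\rm Ad}(u_j)$ with $u_j\in U(P\cap L_{S_j})$, for pairwise disjoint finite sets $S_j\subset I$.

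**Lemma 3.5.** *The group ${\rm Sym}(I)$ and the set of block automorphisms are tame.*

*Proof.* Let $E$ be the set of $(\sigma,\beta')\in{\rm Sym}(\mathbb N)\times\mathcal A_N$ such that
$$
[\beta']\,\Phi[\gamma]\,[\beta']^{-1}=\Phi[\Delta(\sigma)\gamma\Delta(\sigma)^{-1}]\qquad\text{for all }\gamma\in\Lambda .
$$
The right side is locally constant in $\sigma$ by (a), so $E$ is Borel. It projects onto ${\rm Sym}(\mathbb N)$.

For $(\sigma,\beta')\in E$, the class $[\Delta(\sigma)]^{-1}\Phi^{-1}[\beta']$ commutes with $\Lambda$, hence with $[\iota]$. Fixing $(\iota,\iota')\in\mathcal G$, we get
$$
(\Delta(\sigma)\,\iota\,\Delta(\sigma)^{-1},\ \beta'\iota'\beta'^{-1})\in\mathcal G .
$$
So the conjugates of $\iota$ under $\Delta$ form a tame set.

The fixed point free involutions generate ${\rm Sym}(\mathbb N)$, by the Schreier–Ulam theorem. Hence the copy of ${\rm Sym}(\mathbb N)$ acting simultaneously on the columns $c_0,c_1$ is tame. Conjugate by this group one fixed point free involution of the column $c_0$ alone. We find that the symmetric group of that column is tame.

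Two suitable conjugates of this group generate ${\rm Sym}(I)$. Indeed ${\rm Sym}(I')$ and ${\rm Sym}(I'')$ do so whenever $I=I'\cup I''$ and $I'\cap I''$ is infinite [DNT]. So ${\rm Sym}(I)$ is tame.

For each $r$ choose a countable dense set of state preserving unitaries of $M_2(\mathbb C)^{\otimes r}$. Let $\zeta$ be a block automorphism which uses each chosen unitary on infinitely many blocks and leaves infinitely many sites unused.

Modulo ${\rm Int}(M)$, every block automorphism is a product of two, each using only chosen unitaries and leaving infinitely many sites unused. If $\alpha$ is of this kind, place a copy $\zeta'$ of $\zeta$ on half of its unused sites. Both $\zeta'$ and $\alpha\zeta'$ are ${\rm Sym}(I)$-conjugates of $\zeta$. So $\alpha$ lies in the tame group generated by $\zeta$ and ${\rm Sym}(I)$. ∎

*Proof of Theorem 3.1.* If $M_0=\mathbb C$, the automorphisms (2.1) are block automorphisms, and Lemma 2.2 finishes the proof.

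Let $M$ be of type III₀. We show that two further fixed automorphisms suffice to generate all those of the form (2.1). The commutator device below is modelled on catalytic computation; compare [Pt].

Split $I$ into infinite sets $I_1,I_2,I_3,I_4$, and let $\alpha=\prod{\rm Ad}(u_j)$ be as in (2.1). Separating even and odd $j$ and conjugating by permutations, we may assume that all sites involved lie in $I_1$.

Split $I_2$ into infinite sets $I_{2,k}$, $k\ge0$. In each $L_{I_{2,k}}\cong R$ fix a unital copy of every matrix algebra. Let $w_k\in P$ be the field which, at $x$, flips $M_{n_k(x)}(\mathbb C)$ with its copy in $L_{I_{2,k}}$. Put $\Sigma=\prod_k{\rm Ad}(w_k)$.

Conjugation by $\Sigma$ removes the variables $y_k$ from $\alpha$. After this and a summable perturbation, we may assume
$$
u_j=\sum_{a\in G_j}e_a\otimes u_{j,a},\qquad G_j=(\mathbb Z/2)^{W_j},\qquad u_{j,a}\in SU(L_{S_j}).
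$$
Here the $W_j\subset\mathbb N$ are disjoint finite sets, and $e_a$ is the indicator of $\{x|_{W_j}=a\}$. The $S_j\subset I_1\cup I_2$ are disjoint and finite.

Identify $I_3$ with $\mathbb N$. Let $o_k\in P$ equal $1$ where $x_k=0$, and equal the Pauli bit flip at the site $k\in I_3$ where $x_k=1$. Put $\Xi=\prod_k{\rm Ad}(o_k)$. Neither $\Sigma$ nor $\Xi$ depends on $\alpha$.

For each $j$, use fresh sites of $I_4$ to form $(L_{S_j})^{\otimes G_j}$, with $L_{S_j}$ itself as the factor of index $0$. Let $T^b$, $b\in G_j$, be the unitaries translating the factors. Let $q_b$ be the minimal diagonal projections on the sites $W_j\subset I_3$. Then
$$
V_j=\sum_bT^b\otimes q_b\qquad\text{satisfies}\qquad\Xi(V_j)V_j=\sum_ae_a\otimes T^a .
$$

Every special unitary matrix is a commutator, so write $u_{j,a}=v_av_a'v_a^*v_a'^*$. Conjugate $\bigotimes_bv_b$ by $\Xi(V_j)V_j$. The result $U_j$ is, on the set $e_a$, the tensor product of $v_a\in L_{S_j}$ with a unitary on the fresh sites. Construct $U_j'$ from the $v_a'$ in the same way, with other fresh sites. Then
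$$
U_jU_j'U_j^*U_j'^*=u_j .
$$

The constructions for different $j$ take place in commuting algebras. Taking products over $j$ expresses $\alpha$ as a word in $\Xi$ and block automorphisms. Hence $\mathcal A_M$ is tame. ∎

## §4. The Induced Isomorphism of Asymptotic Centralizers

**Theorem 4.1.** *There are a linear or conjugate linear $*$-isomorphism $\Theta:M_\omega\to N_\omega$ and a map $f_0:PU(M)\to PU(N)$ such that:*

a) *$\Theta\circ\gamma=\gamma'\circ\Theta$ for all $(\gamma,\gamma')\in\mathcal G$;*

b) *for every $\omega$-centralizing sequence of unitaries $(u_k)$, the sequence $(f_0(u_k))$ represents $\Theta((u_k))$ up to a scalar.*

We first treat the projective unitary groups.

**Lemma 4.2.** *There is a map $f_0:PU(M)\to PU(N)$ which, applied termwise, induces an isomorphism of topological groups*
$$
f:U(M_\omega)/\mathbb T\to U(N_\omega)/\mathbb T
$$
*with $f\circ\gamma=\gamma'\circ f$ for $(\gamma,\gamma')\in\mathcal G$.*

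*Proof.* By Theorem 3.1 and the Jankov–von Neumann theorem, $\Phi$ and $\Phi^{-1}$ have C-measurable lifts $\mathfrak s:\mathcal A_M\to\mathcal A_N$ and $\mathfrak s':\mathcal A_N\to\mathcal A_M$. Such maps are closed under composition and are Baire measurable. So every map formed from them below has a continuous restriction to a comeager set. For these facts and the Kuratowski–Ulam theorem, see [Kch, §§8, 18, 29]. "Generic" means "in a comeager set".

A sequence in $PU$ is centralizing when it tends to ${\rm id}$ as a sequence of automorphisms. Write $a_k\equiv b_k$ if $a_kb_k^{-1}\to1$ in $PU$. We use the following rule:

(4.1) *If $(a_k)$ is centralizing and $a_kd_kb_k^{-1}=d_k'$, where $d_k$ and $d_k'$ have a common limit in $PU$, then $a_k\equiv b_k$.*

It holds because $a_kd_ka_k^{-1}$ has that same limit. Define maps into $PU(N)$ by
$$
c(u,\alpha)=\mathfrak s(u\alpha)\mathfrak s(\alpha)^{-1},\qquad d(\alpha,\beta)=\mathfrak s(\alpha)\mathfrak s(\alpha^{-1}\beta)\mathfrak s(\beta)^{-1},
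$$
for $u\in PU(M)$ and $\alpha,\beta\in\mathcal A_M$.

**Construction.** Let $\Omega\subset PU(M)$ be a countable dense subgroup. For generic $(\alpha,\beta)$, the map $\mathfrak s$ is continuous on $\Omega\alpha\cup\Omega\beta$, and $d$ is continuous on $\Omega\alpha\times\Omega\beta$. Let $(u_k)$ and $(v_k)$ be centralizing sequences in $\Omega$. Then $c(u_k,v_k\alpha)$ is centralizing, and
$$
d(u_kv_k\alpha,u_k\beta)=c(u_k,v_k\alpha)\,d(v_k\alpha,\beta)\,c(u_k,\beta)^{-1}.
$$
So (4.1) gives
$$
c(u_k,v_k\alpha)\equiv c(u_k,\beta).\tag{4.2}
$$
Fix a $\beta$ for which this holds for generic $\alpha$, and put $f_0(u)=c(u,\beta)$ on $\Omega$.

Any two sequences lie in some such $\Omega$. Hence, for every centralizing $(u_k)$, the $\equiv$-class of $(c(u_k,\alpha))$ has a generic value $F((u_k))$. By (4.2) and the identity $c(uv,\alpha)=c(u,v\alpha)c(v,\alpha)$, the map $F$ is multiplicative.

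Suppose $u_k\to1$ in $PU(M)$. For generic $(w,\alpha)\in PU(M)\times\mathcal A_M$, the identity
$$
c(w,\alpha)=c(wu_k^{-1},u_k\alpha)\,c(u_k,\alpha)
$$
shows that $c(u_k,\alpha)\to1$. Thus $F$ is defined on $\equiv$-classes.

Fix $\Omega$ and compatible metrics. For $u\notin\Omega$ put $f_0(u)=f_0(u')$, where $u'\in\Omega$ is chosen with ${\rm dist}_{PU}(u'u^{-1},1)\le{\rm dist}_{\rm Aut}(u,{\rm id})$. Then $f_0$ induces $F$ on all centralizing sequences.

**Equivariance.** For $(\gamma,\gamma')\in\mathcal G$, put $e(\alpha)=\mathfrak s(\gamma\alpha)\mathfrak s(\alpha)^{-1}\gamma'^{-1}\in PU(N)$. Then
$$
e(u_k\alpha)=c(\gamma u_k\gamma^{-1},\gamma\alpha)\;e(\alpha)\;\big(\gamma'c(u_k,\alpha)\gamma'^{-1}\big)^{-1}.
$$
For generic $\alpha$, (4.1) gives $F\circ\gamma=\gamma'\circ F$.

**Bijectivity.** Define $c'$ and $F'$ from $\mathfrak s'$. For $\alpha\in\mathcal A_M$ and $\beta\in\mathcal A_N$, put
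$$
e(\alpha,\beta)=\mathfrak s'(\mathfrak s(\alpha)\beta)\,\mathfrak s'(\beta)^{-1}\alpha^{-1}\in PU(M).
$$
Then
$$
e(u_k\alpha,\beta)=c'\big(c(u_k,\alpha),\mathfrak s(\alpha)\beta\big)\,e(\alpha,\beta)\,u_k^{-1}.
$$
Choose $\alpha$ generic, and then $\beta$ generic. By (4.1), $F'F={\rm id}$. Symmetrically $FF'={\rm id}$.

Each property obtained says that certain distances formed with $f_0$ and its counterpart for $F'$ tend to zero whenever certain others do. A failure along $\omega$ would give a failure along a subsequence. So the same properties hold along $\omega$, and they define $f$. A diagonal sequence shows in the same way that $f$ and $f^{-1}$ are continuous at $1$. ∎

*Proof of Theorem 4.1.* By Lemma 4.2, $N_\omega$ is non-commutative. So both factors are McDuff and both asymptotic centralizers are of type II₁. By the usual reindexing argument, a separable subset of either one commutes with a $\|\cdot\|_2$-continuous path of projections $e_t$ from $0$ to $1$.

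The paths $pe_t+q(1-e_t)$ show that the space of projections is connected and locally path connected. The homotopies $p_se_t$ show that it is simply connected. The map $p\mapsto1-2p$ makes it a double covering of the set of elements of order at most two in $U/\mathbb T$. Hence $f$ lifts to a unique homeomorphism $\Theta$ of the projection spaces with $\Theta(0)=0$. Uniqueness of lifts gives
$$
\Theta(1-p)=1-\Theta(p),\qquad\Theta(upu^*)=f(u)\Theta(p)f(u)^* .
$$

Let $p$ and $q$ commute, and write $p\triangle q=p+q-2pq$. Then
$$
(1-2\Theta(p))(1-2\Theta(q))=z\,(1-2\Theta(p\triangle q))
$$
for a scalar $z$. As the three operators are symmetries, $z^4=1$. Deforming along $(pe_t,qe_t)$ gives $z=1$. So $\Theta$ preserves commutativity and symmetric differences, and so does $\Theta^{-1}$.

Let ${\rm ctr}$ be the center valued trace. Since $\Theta$ preserves unitary conjugacy in both directions, the formula $h({\rm ctr}\,p)={\rm ctr}\,\Theta(p)$ defines a bijection between the positive unit balls of the centers.

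The values ${\rm ctr}(p\triangle q)$, for commuting $p,q$ with ${\rm ctr}\,p={\rm ctr}\,q=a$, fill the order interval $[0,2\min(a,1-a)]$. Thus $h$ and $h^{-1}$ carry order intervals $[0,c]$ onto intervals of the same form, and so both are monotone.

Both maps are also subadditive, since ${\rm ctr}(p\triangle q)\le{\rm ctr}\,p+{\rm ctr}\,q$. If $a+b\le1$, then $h(b)\le h(1-a)=1-h(a)$. Subadditivity of $h^{-1}$ now gives $h(a)+h(b)\le h(a+b)$. Hence $h$ is additive.

For $p\perp q$ this says ${\rm ctr}(\Theta(p)\triangle\Theta(q))={\rm ctr}\,\Theta(p)+{\rm ctr}\,\Theta(q)$, so $\Theta(p)\perp\Theta(q)$. The same holds for $\Theta^{-1}$.

Apply (D), and compose the anti-isomorphic part with the adjoint. Then $\Theta$ extends to the direct sum of a linear and a conjugate linear $*$-isomorphism. It induces $f$ on symmetries, hence on all unitaries by Lemma 1.2. In particular $\Theta(i1)$ is a scalar, so one of the two summands vanishes.

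Finally, the linear automorphisms $\Theta\gamma\Theta^{-1}$ and $\gamma'$ agree on unitaries up to scalars. They therefore agree on commutators of unitaries, which generate $N_\omega$. ∎

## §5. Spatial Implementation

Now let $N$ be either a model, with data $(\psi,Q,Q_n)$, or an arbitrary II₁ factor, with $Q=N$ and trace $\psi$. Replacing $N$ by its complex conjugate if necessary, we assume that $\Theta$ is linear.

**Theorem 5.1.** *If $N$ is a model, then $\Theta$ is induced by an isomorphism $M^\infty\to N^\infty$.*

Call a sequence of unitaries *deep* if $u_k\in P_{l_k}$ with $\lim_\omega l_k=\infty$. By Lemma 2.1, deep sequences represent all unitaries of $M_\omega$. We begin by removing the scalar ambiguity in $f_0$.

**Lemma 5.2.** *There is a map $g:U(P)\to U(Q)$ with $g(1)=1$ such that $\Theta((u_k))=(g(u_k))$ for every deep sequence.*

*Proof.* Choose $r$ such that $\tau(p)\le1/r$ implies $\tau(\Theta(p))<1/4$ for projections $p\in M_\omega$. Let $g$ be the identity on scalars.

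Let $u\in U(P_n)\setminus P_{n+1}$. By Lemma 1.2, it is within $2^{-n}$ of a product of $4r$ symmetries $1-2p$, with $p\in P_n$ and $\varphi(p)\le1/r$. Replace each by a representative $v$ of $f_0(1-2p)$ with $\psi(v)\ge0$. Let $g(u)\in U(Q)$ be within $2^{-n}$ of the least possible $\|\cdot\|_\psi^\#$-distance from the resulting product.

Along a deep sequence, each $(v_k)$ is a scalar multiple of $1-2\Theta((p_k))$. The latter has strictly positive trace, so the scalar is $1$. The product is $\omega$-centralizing, hence asymptotically in $U(Q)$. ∎

A $P_m$-$Q$ correspondence $H$ is a *link* if
$$
\lim_\omega\|x_k\eta-\eta y_k\|=0,\qquad\eta\in H,\tag{5.1}
$$
whenever $x_k\in P_m$ and $y_k\in Q$ are bounded sequences with $\Theta((x_k))=(y_k)$.

**Lemma 5.3.** *For some $m$ there is a non-zero link of finite right dimension.*

*Proof.* **A representation.** Put $\varepsilon=1/100$. By Lemma 5.2,
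$$
\delta_l=\sup_{u,v\in U(P_l)}\|g(uv)-g(u)g(v)\|_2\to0 .
$$
By that lemma and the uniform continuity of $\Theta$ on unitaries, there are $n$ and $K$ with $\delta_n\le\varepsilon$ and
$$
\|g(u)-g(v)\|_2\le\varepsilon+K\|u-v\|_2\qquad\text{on }U(P_n).
$$
On a maximal $\varepsilon/K$-separated subset, $g$ is $2K$-Lipschitz. Extend it from there by Kirszbraun's theorem, and project in $L^2(Q)$ onto the unit ball of $Q$. We obtain a Lipschitz map $\tilde g$ within $4\varepsilon$ of $g$.

Since $P_n$ is hyperfinite, a limit of Haar measures gives an invariant mean $\mathbf m$ on the bounded uniformly continuous functions on $U(P_n)$. Put
$$
\phi(u)=\mathbf m_v\big(\tilde g(uv)\tilde g(v)^*\big)\in Q .
$$
Then $\phi$ is continuous and $\|\phi(u)-g(u)\|_2\le9\varepsilon$. It is positive definite, because
$$
\phi(u_i^{-1}u_j)=\mathbf m_v\big(\tilde g(u_i^{-1}v)\,\tilde g(u_j^{-1}v)^*\big).
$$
The GNS construction gives a right $Q$-module $H$, a continuous representation $\pi$ of $U(P_n)$ commuting with $Q$, and a vector $\xi$ with $\langle\pi(u)\xi y,\xi\rangle=\psi(\phi(u)y)$. Writing $\Pi(u)\eta=\pi(u)\eta g(u)^*$, we have
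$$
\|\xi y\|\le\|y\|_2,\qquad\|\Pi(u)\xi-\xi\|^2\le18\varepsilon<1-9\varepsilon\le\|\xi\|^2 .
$$

**The asymptotic condition.** Let $K_l$ be the closed convex hull of $\Pi(U(P_l))\xi$, and let $\xi_l$ be its vector of least norm. For $\zeta\in K_l$,
$$
\|\zeta-\xi_l\|^2\le\|\zeta\|^2-\|\xi_l\|^2 .
$$
The $K_l$ decrease, so $\xi_l$ converges to a vector $\eta$. It is non-zero by the preceding estimate.

For $u\in U(P_l)$, the vector $\Pi(u)\xi_l$ is within $\delta_l$ of $K_l$ and has norm $\|\xi_l\|$. Hence
$$
\lim_l\ \sup_{u\in U(P_l)}\|\pi(u)\eta-\eta g(u)\|=0.\tag{5.2}
$$
The vectors satisfying (5.2) form a closed subspace. It is invariant under $\pi$ and $Q$, because $\pi$ is continuous and deep sequences and their images are centralizing. Replace $H$ by this subspace.

**Finite dimension.** Take a non-zero right bounded vector $\eta$, with operator $L_\eta:y\mapsto\eta y$. Then $a=L_\eta L_\eta^*$ has finite trace in ${\rm End}(H_Q)$, and
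$$
\|\pi(u)a\pi(u)^*-a\|_{2,\rm Tr}\le2\|L_\eta\|\,\|\pi(u)\eta-\eta g(u)\| .
$$
Average $a$ over $U(P_m)$ for large $m$, and take a spectral projection. We may thus assume that $H\neq0$ has finite right dimension, with $\pi$ now a representation of $U(P_m)$.

**Linearity.** Let $C\subset P_m$ be a unital matrix algebra, and suppose $\sum c_iu_i=0$ with $u_i\in U(C)$. For $k\ge m$ choose $w_k\in U(P_m)$ with $w_kCw_k^*\subset P_k$. By (5.2) and the linearity of $\Theta$,
$$
\pi(w_k)\Big(\sum c_i\pi(u_i)\Big)\pi(w_k)^*\to0
$$
strongly along $\omega$. Since ${\rm End}(H_Q)$ has a finite trace, $\sum c_i\pi(u_i)=0$. So $\pi|_{U(C)}$ is a multiple of the standard representation.

Write $P_m=Z\bar\otimes R$, and exhaust it by algebras $\mathbb C^b\otimes M_d(\mathbb C)$ with $d$ a power of $2$. Consider an irreducible constituent of $\pi|_{SU(d)^b}$, with highest weights $\lambda_1,\dots,\lambda_b$. Its restriction to the diagonal contains the representation of highest weight $\sum\lambda_i$. This sum is therefore the first fundamental weight. Hence one factor acts by the standard representation and the others act trivially.

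It follows that $\pi|_{SU(d)^b}$ extends uniquely to a $*$-representation of $\mathbb C^b\otimes M_d(\mathbb C)$, and these extensions are compatible. The trace pulls back to $\nu\otimes\tau$, where
$$
\nu(z)=\tfrac14\|\pi(1-2z)-1\|^2_{2,\rm Tr}
$$
for projections $z\in\mathbb C^b$. By continuity of $\pi$, $\nu$ is absolutely continuous with respect to $\varphi|_Z$. So we obtain a normal representation of $P_m$. It agrees with $\pi$ on the dense union of the groups $SU(d)^b$, hence everywhere. Now (5.2) gives (5.1). ∎

**Lemma 5.4.** *If $N$ is a model, there are reductions $(\tilde M,\tilde P)$ and $(\tilde N,\tilde Q)$, and an isomorphism $\pi:\tilde P\to\tilde Q$ which induces $\Theta$.*

*Proof.* Take $H$ from Lemma 5.3. Since $\Theta$ is bijective, the condition (5.1) is symmetric. The argument for finite dimension, applied on the other side, gives a non-zero $P_m$-$Q_l$ subcorrespondence $H_1$ of finite left dimension.

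Choose a diagonal matrix unit $e'$ of level $l$ in $N$ with $H_1e'\neq0$. By Lemma 2.1(i), $\overline{H_1e'}\subset He'$ is a $P_m$-$e'Qe'$ correspondence. The commutant of each of the two actions is finite. The algebra $P_m$ is a finite direct sum of algebras isomorphic to corners $ePe$. Cutting by central projections, we obtain a non-zero $ePe$-$e'Qe'$ correspondence, again called $H$, which is finitely generated on both sides.

Write $H=qL^2(e'Qe')^r$, and let $(\tilde N,\tilde Q)$ be the reduction by $q$. The left action is a normal unital homomorphism $\pi:ePe\to\tilde Q$. The condition (5.1) says that $\pi$ induces $\Theta$. Put $B=\pi(ePe)$.

**The relative commutant.** Let $D$ be maximal abelian in $B'\cap\tilde Q$. As $E_B(D)=Z(B)$, the finitely generated $B$-module $L^2(\tilde Q)\subset H^r$ contains $L^2(B)\otimes_{Z(B)}L^2(D)$. So $D$ has finite dimension over $Z(B)$. Symmetrically, it has finite dimension over $Z(\tilde Q)$.

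Hence some non-zero projection $d\in D$ satisfies $Dd=Z(B)d=Z(\tilde Q)d$. The maximal abelian algebra $Dd$ is then central in $d(B'\cap\tilde Q)d$, and so equals it. Replace $q$ by $d$, and $e$ by the support of $\pi$. Now $\pi$ is injective and
$$
B'\cap\tilde Q=Z(B)=Z(\tilde Q).
$$

We claim that $B'\cap\tilde N=Z(\tilde Q)$. In type II₁ there is nothing to prove. In type III₀ it follows from $Z(\tilde Q)'\cap\tilde N=\tilde Q$. In type III$_\lambda$, $0<\lambda<1$, the periodic modular group acts on $B'\cap\tilde N$ with scalar fixed points. Each eigenoperator is then a multiple of a unitary, and the KMS condition forces its eigenvalue to be $1$. This proves the claim.

**Surjectivity.** Let $\xi\in L^2(\tilde N)$ be the vector of the reduced state. Consider the $\tilde Q$-$\tilde N$ correspondence $L^2(\tilde Q)\otimes_BL^2(\tilde N)$, with cyclic vector $\zeta=1\otimes\xi$. For $y\in\tilde Q$,
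$$
\|y\zeta-\zeta y\|^2=2\|y-E_B(y)\|_2^2.\tag{5.3}
$$
As $\Theta$ is onto, every centralizing sequence lies asymptotically in $B$. So this correspondence is centrally trivial, and by Lemma 2.3 it embeds in a multiple of $L^2(\tilde N)$.

The components of $\zeta$ commute with $B$. Since $B$ centralizes the state, they lie in the closure of $(B'\cap\tilde N)\xi=Z(\tilde Q)\xi$. Hence $\zeta$ commutes with $\tilde Q$, and (5.3) gives $B=\tilde Q$. ∎

*Proof of Theorem 5.1.* Tensor the isomorphism of Lemma 5.4 with $B(\ell^2)$, keeping the notation. The projections defining the reductions are now properly infinite. We extend $\pi$ to a normal embedding $\tilde M\to\tilde N$. If $M$ is of type II₁, then $\tilde M=\tilde P$ and there is nothing to do.

Otherwise $\tilde M=\tilde P\rtimes_\vartheta\mathbb Z$. Put $\gamma=\pi\vartheta\pi^{-1}\in{\rm Aut}(\tilde Q)$. Since $\vartheta$ is inner in $\tilde M$, the automorphism $\gamma$ fixes the class of every sequence in $\tilde Q$ which is centralizing in $\tilde N$.

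Lemma 2.3, applied to $\gamma$ and $\gamma^{-1}$, shows that the $\tilde Q$-$\tilde N$ correspondences $L^2(\tilde N)$ and ${}_\gamma L^2(\tilde N)$ are quasi-equivalent. Both have the abelian commutant $Z(\tilde Q)$, so they are equivalent. Thus a unitary $U\in\tilde N$ implements $\gamma$.

By freeness, the expectation onto $\tilde Q$ annihilates $U^k$ for $k\neq0$. So $\tilde Q$ and $U$ generate $\tilde Q\rtimes_\gamma\mathbb Z$, and $\pi$ extends.

In the same way $\pi^{-1}$ extends to an embedding $\pi':\tilde N\to\tilde M$. The composition $\pi\pi'$ fixes $\tilde Q$. If $N$ is of type III, it therefore multiplies the generating unitary by an element of $Z(\tilde Q)$. In either case $\pi$ is onto.

Finally, the projections defining $\tilde M$ and $\tilde N$ are equivalent to $1$ in $M^\infty$ and $N^\infty$. Conjugation by the corresponding isometries respects the identifications of asymptotic centralizers. ∎

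## §6. Isomorphisms of Outer Automorphism Groups

*Proof of the Theorem.* ii) Replacing a factor of type II$_\infty$ by $R$, we may assume that both factors are models. Theorems 4.1 and 5.1 give a linear or conjugate linear $\pi:M^\infty\to N^\infty$ inducing $\Theta$. Write $\pi_*[\alpha]=[\pi\alpha\pi^{-1}]$.

By Theorem 4.1(a), the element $\chi(a)=\Phi(a)\pi_*(a)^{-1}$ acts trivially on $N_\omega$. By (C) it is central in ${\rm Out}_0(N)$. So $\chi$ is a homomorphism from ${\rm Out}_0(M)$ to an abelian group. It is trivial by Lemma 1.1.

i) By Lemma 1.1, an isomorphism ${\rm Out}(M)\to{\rm Out}(N)$ carries ${\rm Out}_0(M)$ onto ${\rm Out}_0(N)$. Since ${\rm Aut}_\theta(\mathcal C)$ contains the flow itself, (B) shows that ${\rm Out}_0={\rm Out}$ exactly in types II₁ and III₁. The center distinguishes these two, and (A) then gives $M\cong N$.

In the remaining cases both factors are infinite and (ii) applies. Thus $M$ is isomorphic to $N$ or to its conjugate, hence to $N$.

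iii) By (ii), every automorphism of ${\rm Out}(R)$ comes from a linear or conjugate linear automorphism of $R^\infty$. A linear one acting trivially is centrally trivial by (C), hence inner by (B). A conjugate linear one cannot act trivially, since it conjugates Connes' obstruction, which takes the value $e^{2\pi i/3}$ on a class of order three [Cnn4].

The modulus and the linearity type define a homomorphism from this group onto $\mathbb R_+^*\times\mathbb Z/2$. Its kernel is ${\rm Out}(R)$.

iv) Suppose ${\rm Out}_0(N_1)\cong{\rm Out}(R)$. The conclusion is unaffected by complex conjugation, so we may assume that $\Theta$ is linear. Lemma 5.3 gives an embedding $\pi$ of $P_m\cong R$ into a finite amplification $N_1^t$, inducing $\Theta$. Put $N_0=\pi(P_m)'\cap N_1^t$.

Since $\pi$ sends central sequences to central sequences, averaging shows that the algebras
$$
\pi(P_l)'\cap N_1^t=\pi(P_l'\cap P_m)\vee N_0
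$$
increase to $N_1^t$. So $N_1^t=\pi(P_m)\bar\otimes N_0$. As $\Theta$ is onto, a central sequence of $N_0$ lies asymptotically in $\pi(P_m)$, and so is trivial. Thus $N_0$ is full and $N_1\cong R\bar\otimes N_0$.

Conversely, let $N_0$ be full. By the spectral gap theorem [Cnn3, Theorem 2.1], the central sequences of $R\bar\otimes N_0$ lie asymptotically in $R$. So Lemma 2.1(ii) holds with the tails of $R$ as the $P_n$. The proof of Lemma 2.2 then gives ${\rm Out}_0(R\bar\otimes N_0)={\rm Out}(R)\otimes{\rm id}$. ∎

The restriction to ${\rm Out}_0$ in (ii) is necessary, and the possible deviation is easy to describe.

**Corollary 6.1.** *Let $M$ be an AFD factor of type* II$_\infty$ *or* III$_\lambda$, $0\le\lambda<1$. *The automorphisms of the abstract group ${\rm Out}(M)$ are exactly the maps*
$$
a\longmapsto\pi_*\big(\chi({\rm mod}\,a)\,a\big),
$$
*where $\pi$ is a linear or conjugate linear automorphism of $M$, and $\chi$ is an arbitrary one-cocycle of the discrete group ${\rm Aut}_\theta(\mathcal C)$ with values in $H^1_\theta$.*

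*Proof.* By Lemma 1.1 and (ii), it suffices to consider an automorphism $\Psi$ fixing ${\rm Out}_0(M)$ pointwise. Then $\Psi(a)a^{-1}$ centralizes ${\rm Out}_0(M)$, and so lies in $H^1_\theta$. As a function of $a$ it is a one-cocycle, trivial on ${\rm Out}_0(M)$. Hence it factors through the modulus.

Conversely, each such $\chi$ defines an automorphism, whose inverse is defined by $\chi^{-1}$. ∎
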